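\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\cC}{\mathcal C}
\newcommand{\cL}{\mathcal L}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator*{\Ave}{Ave}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemm}{Lemma}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\numberwithin{equation}{section}

\begin{document}

\title[Global rigidity for partially hyperbolic actions]
{Global rigidity for partially hyperbolic $\Z^k$ actions on the torus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a smooth $\Z^k$ action on a torus whose linear part has no rank-one
factor. We prove that it is smoothly conjugate to an affine action if it contains
one partially hyperbolic element with quasi-isometric strong foliations and its
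center Lyapunov exponents are zero or small. The condition on the exponents is
automatic for totally partially hyperbolic actions. The center may have any
dimension, and no invariant volume, accessibility, or closeness to a linear model
is assumed. On tori, this extends both the global theorem of Rodriguez Hertz and
Wang for Anosov actions and the local theorem of Damjanovi\'c and Katok.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Local and global rigidity of $\Z^k$ actions}

Let $\alpha$ be an action of $\Z^k$ by $C^\infty$ diffeomorphisms of $\T^d$. Its
\emph{linear part} is the induced representation $\rho:\Z^k\to GL(d,\Z)$ on first
homology. A \emph{rank-one factor} of $\rho$ is a nontrivial quotient torus on
which $\rho$ acts through a virtually cyclic group. Our standing assumption is

\smallskip
{\it (HR) The linear part $\rho$ has no rank-one factor.}
\smallskip

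Damjanovi\'c and Katok \cite{DK} proved that actions by automorphisms satisfying
(HR) are locally rigid. Damjanovi\'c and Fayad \cite{DF} studied what remains of
this for affine actions when (HR) fails. Both papers use a KAM scheme, so they
apply only to actions close to an affine one in a high norm.

Closeness is unnecessary if $\alpha$ contains an Anosov diffeomorphism. After the
work of Rodriguez Hertz \cite{RH2} and of Fisher, Kalinin and Spatzier \cite{FKS},
Rodriguez Hertz and Wang \cite{RHW} proved that every such action satisfying (HR)
is smoothly conjugate to an affine action. These proofs start from the topological
conjugacy given by the Franks--Manning theorem and show that it is smooth.

Many linear actions satisfying (HR) have no hyperbolic element. There are
irreducible examples on $\T^d$ for every even $d\ge6$ \cite{DK}. In their homotopy
classes there is no conjugacy to start from, and the nonlinear action is not known
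beforehand to be mixing or even transitive. This is the reason given in \cite{SY}
for regarding global rigidity of partially hyperbolic actions as out of reach. In
this paper we construct the missing conjugacy on tori and prove that it is smooth.

\subsection{Global rigidity of partially hyperbolic actions on the torus}

A diffeomorphism $f$ is \emph{partially hyperbolic} if it preserves a continuous
splitting $E^s\oplus E^c\oplus E^u$ of the tangent bundle, with $E^s,E^u\neq0$,
such that for some $n\ge1$ and all unit vectors $v^*\in E^*$ at a common point
$$|Df^nv^s|<|Df^nv^c|<|Df^nv^u|,\qquad |Df^nv^s|<1<|Df^nv^u|.$$
We allow $E^c=0$. If $f=\alpha(a_0)$, the splitting is preserved by the whole
action. The \emph{center exponents} of $\alpha$ are the Lyapunov functionals of
$D\alpha|_{E^c}$ for all ergodic $\alpha$-invariant measures. The bundles $E^s$ and
$E^u$ are tangent to the \emph{strong foliations} $W^s$ and $W^u$.

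\begin{definition}
A foliation of $\T^d$ is \emph{quasi-isometric} if any two points $x,y$ of a leaf
of its lift to $\R^d$ are joined in that leaf by a curve of length at most
$C|x-y|+C$.

The action $\alpha$ is \emph{totally partially hyperbolic} with center $E^c$ if the
$a\in\Z^k$ for which $\alpha(a)$ is partially hyperbolic with center bundle $E^c$
have a dense set of directions in $\R^k$.
\end{definition}

\begin{theo}\label{main}
Let $\alpha$ be a $C^\infty$ action of $\Z^k$ on $\T^d$ satisfying (HR). The
following are equivalent.

(1) $\alpha$ is $C^\infty$ conjugate to an affine action.

(2) Some element of $\alpha$ is partially hyperbolic with quasi-isometric strong
foliations, and the center exponents of $\alpha$ vanish.

(3) $\alpha$ is totally partially hyperbolic, and one of the elements in the
definition has quasi-isometric strong foliations.
\end{theo}

Assumption (HR) cannot be dropped. As in \cite{DF}, take the product of a linear
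Anosov action with a non-linearizable action on the circle having an irrational
rotation number. It satisfies (2) and (3) but not (1).

If $E^c=0$, the strong foliations are quasi-isometric by the Franks--Manning
theorem, and Theorem \ref{main} is the toral case of \cite{RHW}. Our proof does not
use \cite{RHW}.

The closest earlier global result is due to Sandfeldt \cite{Sa}. He treats actions
on Heisenberg nilmanifolds with a one-dimensional center, also under the
quasi-isometry hypothesis, and he needs no condition on the exponents. There the
center leaves are circles and the affine models are accessible. The classification
of totally partially hyperbolic actions in \cite{DSVX} assumes a strong form of
accessibility, together with invariant metrics. The affine models on tori with
$E^c\ne0$ are not accessible, and their center leaves are not compact. Local
rigidity, in a high norm, has been extended to nilmanifolds and other homogeneous
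spaces; see Z.~J.~Wang \cite{W} and the earlier preprint \cite{SY}.

We do not know whether the quasi-isometry hypothesis can be removed, and we do not
treat nilmanifolds.

\subsection{Exact statement with small center exponents}

The implication from (2) to (1) holds under an open condition on the center.

\begin{theo}\label{main2}
Let $\rho$ satisfy (HR), and let $a_0\in\Z^k$ and $\lambda>0$. There is
$\delta=\delta(\rho,a_0,\lambda)>0$ with the following property. Let $\alpha$ be a
$C^\infty$ action with linear part $\rho$, and let $f=\alpha(a_0)$ be partially
hyperbolic with quasi-isometric strong foliations. Assume that for some $C$ and all
$n\ge0$, $a\in\Z^k$,
\begin{equation}\label{hyp}
\|Df^n|_{E^s}\|+\|Df^{-n}|_{E^u}\|\le Ce^{-\lambda n},\qquad
\|D\alpha(a)|_{E^c}\|\le Ce^{\delta|a|}.
\end{equation}
Then $\alpha$ is conjugate to an affine action by a $C^\infty$ diffeomorphism
homotopic to the identity.
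\end{theo}

The threshold $\delta$ depends neither on $C$ nor on any norm of $\alpha$. The
hypotheses hold near every affine action satisfying (HR), so local rigidity of
these actions is a special case.

In Section \ref{s.hol} we parametrize the strong foliations by actions of the
linear stable and unstable spaces. In Section \ref{s.nil} we show that these two
actions generate a nilpotent group on a minimal set. In Section \ref{s.conj} we
average the linear center coordinate over this group. A dimension count shows that
the minimal set is the whole torus and that the averages converge, which gives a
H\"older conjugacy. Section \ref{s.wall} produces partially hyperbolic elements in
all Weyl chambers. Sections \ref{s.smooth} and \ref{s.main} complete the proofs.
Standard tools are stated in the Appendix.

Several ideas are borrowed. The return maps to a center leaf and their distortion
estimates come from Rodriguez Hertz's work on stable ergodicity \cite{RH}. The
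relations between Lyapunov foliations go back to \cite{DK2}, and the use of the
Gleason--Palais theorem for groups of such paths follows \cite{SV}. Lemma
\ref{normal} replaces the $\pi$-partition argument of \cite{KS}. Building a
conjugacy by averaging is a device of Herman \cite{H}. Crossing one wall at a time
is the strategy of \cite{RHW}. Our way of doing it combines an approximate
specification property, as in \cite{Ma}, with the Bochi--Gourmelon criterion, as in
\cite{DG}.

\section{The holonomy actions}\label{s.hol}

Through Section \ref{s.smooth} we assume the hypotheses of Theorem \ref{main2}. We
decrease $\delta>0$ finitely many times, always in terms of $(\rho,a_0,\lambda)$
only. The constants $C,c>0$ may depend on $\alpha$. Lifts to $\R^d$ are denoted by
the same letters as the objects on $\T^d$, and \emph{periodic} means
$\Z^d$-periodic.

\subsection{The linear part}

Write $\R^d=\bigoplus_\chi L_\chi$, where the \emph{weights} $\chi$ are linear forms
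on $\R^k$ and the $L_\chi$ are $\rho$-invariant subspaces with
$$\|\rho(a)|_{L_\chi}\|\le C(1+|a|)^de^{\chi(a)}.$$
Put $L^c=L_0$ and $L^h=\bigoplus_{\chi\neq0}L_\chi$, and let $\pi^c,\pi^h$ be the
corresponding projections. For a linear form $\chi\ne0$ and for $b\in\R^k$ put
$$U_\chi=\bigoplus_{t>0}L_{t\chi},\qquad L^+(b)=\bigoplus_{\chi(b)>0}L_\chi .$$
The kernels of the nonzero weights are the \emph{walls}. The components of their
complement are the \emph{chambers}. We call $b$ \emph{admissible} if it lies on at
most one wall. The following consequence of (HR) is proved in \S\ref{a.equi}.

\begin{lemm}\label{equi}
There are at least two walls. Let $b$ be admissible and let $B_N$ be the ball of
radius $N$ in $L^+(b)$. For each $\gamma\in(0,1]$ there is $\kappa>0$ such that
$$\Big|\Ave_{v\in B_N}\varphi(y+v)-\int_{\T^d}\varphi\Big|
\le CN^{-\kappa}\|\varphi\|_{C^\gamma}$$
for all $y\in\T^d$ and $\varphi\in C^\gamma(\T^d)$. In particular, for some
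$\kappa>0$ and all large $N$, the ball $B_N$ is $N^{-\kappa}$-dense in $\T^d$.
\end{lemm}

\subsection{Parametrization of the strong foliations}

Put $L^u=L^+(a_0)$ and $L^s=L^+(-a_0)$. We write $v^s,v^u,v^c$ for the components
of a vector $v$.

\begin{prop}\label{hol}
We have $L^h=L^s\oplus L^u$ and $\dim E^*=\dim L^*$ for $*=s,c,u$. There are a
H\"older map $\Phi:\R^d\to L^h$ and continuous actions $v\mapsto\eta_v$ of $L^s$ and
of $L^u$ on $\R^d$, commuting with $\Z^d$, with the following properties.

(a) $\Phi-\pi^h$ is periodic, $\Phi\circ\alpha(a)-\rho(a)\Phi$ is constant, and
$$\Phi\circ\eta_v=\Phi+v,\qquad \alpha(a)\eta_v=\eta_{\rho(a)v}\alpha(a).$$
The orbits of the two actions are the leaves of $W^s$ and $W^u$.

(b) $E^c$ is tangent to an $\alpha$-invariant foliation with uniformly $C^2$ leaves,
and $\Phi$ is constant on these leaves. If $y$ is close to $x$ and
$v=\Phi(y)-\Phi(x)$, then $y$ is joined to $\eta_{v^s}\eta_{v^u}x$ by a center curve
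of length at most $C|x-y|$.

(c) $|\eta_vx-x|\le C|v|^\theta$ for $|v|\le1$.

(d) Each $\eta_v$ maps center leaves to center leaves. If $N\ge2$ and $|v|\le N$,
its first two derivatives along them are at most $CN^{C_1\delta}$, and
$|\pi^c(\eta_vx-x)|\le C(\log N)^{d+1}$.

(e) If $\Phi(x)=\Phi(y)$, $a\neq0$, and
$|\alpha(na)x-\alpha(na)y|\le Ce^{-2\delta|a|n}$ for infinitely many $n>0$, then
$x=y$.

The constants $\theta>0$ and $C_1$ depend only on $(\rho,a_0,\lambda)$.
\end{prop}

\begin{proof}
We construct $\Phi$ as Franks did \cite{F}. Take $a_1\in\Z^k$ on no wall. For a
continuous periodic $\psi:\R^d\to L^h$, the equation
$\varphi\circ\alpha(a_1)-\rho(a_1)\varphi=\psi$ has a unique bounded solution, given
by two geometric series. It is periodic, it is H\"older if $\psi$ is smooth, and it
is constant if $\psi$ is constant. This gives a H\"older map $\Phi$ with
$\Phi-\pi^h$ periodic and $\Phi\circ\alpha(a_1)=\rho(a_1)\Phi$. Lifts commute up to
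integer translations. Hence $\Phi\circ\alpha(a)-\rho(a)\Phi$ solves such an equation
with $\psi$ constant, and so it is constant. Being at bounded distance from $\pi^h$,
the map $\Phi$ is onto. Since $f-\rho(a_0)$ is bounded, we also have
\begin{equation}\label{drift}
|\pi^c(f^{\pm n}x-f^{\pm n}y)|\le Cn^d(|x-y|+n),\qquad n\ge1.
\end{equation}

By \S\ref{a.fol}, there are center, center-stable and center-unstable foliations.
So any $y$ close to $x$ is reached from $x$ by an unstable, a stable and a center
curve, in this order, each of length at most $C|x-y|$.

If $x,y$ are joined by a center curve, then \eqref{hyp} gives
$|\rho(a)(\Phi(x)-\Phi(y))|=O(e^{\delta|a|})$. For small $\delta$ this forces
$\Phi(x)=\Phi(y)$. If $y\in W^u(x)$, then $\rho(-na_0)(\Phi(y)-\Phi(x))\to0$, so
$\Phi(y)-\Phi(x)\in L^u$. If moreover $\Phi(y)=\Phi(x)$, then $|f^nx-f^ny|$ grows at
most polynomially by \eqref{drift}, and quasi-isometry gives $x=y$. Thus $\Phi$ maps
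$W^u(x)$ injectively into $\Phi(x)+L^u$. The same holds for $W^s$.

A component of $\Phi$ outside $L^s\oplus L^u$ would therefore be locally constant,
which is impossible. So $L^h=L^s\oplus L^u$. The component $\Phi^u$ maps a small
neighborhood of $x$ into the image of a closed unstable disc. By Baire's theorem
one such image has interior in $L^u$. Since $\Phi^u$ embeds the disc, we get
$\dim E^u=\dim L^u$, and similarly $\dim E^s=\dim L^s$.

By invariance of domain and compactness, the image under $\Phi$ of a local unstable
disc at $x$ contains a ball of uniform radius about $\Phi(x)$ in $\Phi(x)+L^u$.
Iterating $f$ gives $\Phi(W^u(x))=\Phi(x)+L^u$. For $v\in L^u$ let $\eta_vx$ be the
point of $W^u(x)$ at which $\Phi$ equals $\Phi(x)+v$, and do the same for $L^s$. For
small $v$ this is continuous in $(v,x)$ by compactness, and the group law gives
continuity everywhere. Statements (a) and (b) follow.

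For (c), take $v\in L^u$ and $n=\lfloor\log(1/|v|)/\log\|\rho(a_0)\|\rfloor$. Then
$f^n\eta_vx$ is at bounded unstable distance from $f^nx$, so
$|\eta_vx-x|\le Ce^{-\lambda n}$.

For (d), note that on a center plaque $\eta_v$ is the unstable holonomy, because
$\Phi$ is constant on center leaves. For $|v|\le1$ it is uniformly $C^2$ by
\S\ref{a.fol}. For $|v|\le N$ write $\eta_v=f^n\eta_{v'}f^{-n}$ with $|v'|\le1$ and
$n=O(\log N)$, and apply \S\ref{a.growth}(ii) and \eqref{drift}. The case $v\in L^s$
of (c) and (d) is symmetric.

In (e), by (b) the points $\alpha(na)x$ and $\alpha(na)y$ are joined by a center
curve of length $O(e^{-2\delta|a|n})$. Its preimage has length $O(e^{-\delta|a|n})$.
\end{proof}

\section{The holonomy group on a minimal set}\label{s.nil}

Let $\Lambda$ be a minimal nonempty closed subset of $\T^d$ invariant under $\alpha$
and all the $\eta_v$. We also write $\Lambda$ for its preimage in $\R^d$.

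\begin{prop}\label{nil}
The restrictions of the maps $\eta_v$, $v\in L^s\cup L^u$, to $\Lambda\subset\R^d$
generate a nilpotent group of step at most two.
\end{prop}

\subsection{Reduction to opposite weights}

Each $U_\chi$ lies in $L^s$ or in $L^u$. Let $v\in U_\chi$ and $w\in U_{\chi'}$,
where the weights $\chi,\chi'$ are not negatively proportional. Choose $a\in\Z^k$
with $\chi(a),\chi'(a)<0$. The points $x$ and $y=[\eta_v,\eta_w]x$ have the same
image under $\Phi$, and
$$\alpha(na)y=[\eta_{\rho(na)v},\eta_{\rho(na)w}]\,\alpha(na)x.$$
For small $\delta$, parts (c) and (e) of Proposition \ref{hol} give $x=y$. So
$\eta_v$ and $\eta_w$ commute.

It remains to treat each pair $U_\chi,U_{-\chi}$ of nonzero spaces separately. Fix
such a pair. The free product $F=U_\chi*U_{-\chi}$ acts on $\R^d$. For $x\in\T^d$,
let $S(x)\subset F$ be the stabilizer of any lift of $x$.

Choose an admissible $b\in\ker\chi$ and put $V=L^+(b)$. By the previous paragraph,
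the actions of the spaces $U_{\chi'}\subset V$ combine into an action $\eta$ of $V$,
which commutes with $F$. Hence
\begin{equation}\label{Sinv}
S(\eta_vx)=S(x)\quad(v\in V),\qquad S(\alpha(a)x)=\rho(a)S(x).
\end{equation}
The group $V\rtimes\Z^k$ is solvable, so it has an ergodic invariant probability
measure $\mu$ on $\Lambda$.

\begin{lemm}\label{normal}
For $\mu$-almost every $x$, the subgroup $S(x)$ is normal in $F$.
\end{lemm}

\subsection{Proof of Proposition \ref{nil}}

We first deduce the proposition from the lemma. Suppose that $S(x)$ is normal, and
regard $x$ as a point of $\R^d$. Then $\cL_x=F/S(x)$ is a group of homeomorphisms of
the closure of $Fx+\Z^d$. With the topology of uniform convergence it is path
connected, and $\ell\mapsto\ell x$ is a continuous injection into $\R^d$. By the
Gleason--Palais theorem (\S\ref{a.three}) it carries the structure of a connected
Lie group, of dimension at most $d$. Its Lie algebra is generated by $U_\chi$ and
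$U_{-\chi}$.

Brackets of length at most $d$ span this Lie algebra. By the ball-box theorem, for
small $Z$ the element $\exp Z$ is a product of a bounded number of elements of
$U_{\pm\chi}$ of size $O(|Z|^{1/d})$. Now let $Z$ be a bracket $[w_1,w_2]$ or
$[w_1,[w_2,w_3]]$ of vectors of $U_{\pm\chi}$. Proposition \ref{hol}(c) gives
\begin{equation}\label{ballbox}
|(\exp Z)x-x|\le C(x)\Big(\prod|w_i|\Big)^{\theta/d}
\qquad\text{whenever }\prod|w_i|\le1.
\end{equation}
The commutator formula expresses $(\exp Z)x$ as the limit of a sequence of words,
independent of $x$, applied to $x$. So the best constant $C(x)$ is measurable.

Suppose that $w_i\in L_{\chi_i}$ and $\omega=\sum\chi_i\ne0$. There are finitely
many such $\omega$, and for each we fix $a$ with $\omega(a)<0$. The homomorphism
$\ell\mapsto\Phi(\ell x)-\Phi(x)$ has abelian image, so
$\Phi((\exp Z)x)=\Phi(x)$. Conjugation by $\alpha(na)$ is an isomorphism
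$\cL_x\to\cL_{\alpha(na)x}$ which sends $w_i$ to $\rho(na)w_i$. For almost every
$x$, the sequence $C(\alpha(na)x)$ has a bounded subsequence. Along it,
\eqref{ballbox} gives
$$|\alpha(na)(\exp Z)x-\alpha(na)x|=O(e^{n\theta\omega(a)/2d}).$$
For small $\delta$, Proposition \ref{hol}(e) yields $(\exp Z)x=x$. The same holds
for the multiples of $Z$, so $Z=0$.

If a triple bracket has $\omega=0$, its inner bracket has weight $-\chi_1\neq0$ and
vanishes. So all triple brackets vanish, and $S(x)\supset[F,[F,F]]$ for almost
every $x$. The set of all $x$ with this property is closed and invariant under
$\alpha$ and all the $\eta_v$. It meets $\Lambda$, so it contains $\Lambda$. \qed

\subsection{Proof of Lemma \ref{normal}}

Let $U$ be $U_\chi$ or $U_{-\chi}$, and let
$$P(x)=\{w\in U:\ S(\eta_wx)=S(x)\}$$
be the normalizer of $S(x)$ in $U$. We must show that $P(x)=U$ almost everywhere.

The subgroup $P(x)$ is closed, because $\eta_w\circ s\circ\eta_{-w}$ depends
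continuously on $w$ for each $s\in F$. Encode $S(x)$ by the sequence of closed sets
$$\{(w_1,\dots,w_l)\in(U_\chi\cup U_{-\chi})^l:\ w_1\cdots w_l\in S(x)\},
\qquad l\ge1.$$
These sets depend upper semicontinuously on $x$. So $S$, and therefore $P$, are
measurable maps into compact metrizable spaces, for the Chabauty topology.

We have $P(\alpha(a)x)=\rho(a)P(x)$, and some $\rho(a)$ expands $U$. Apply
Poincar\'e recurrence to the distance from $0$ to the other components of $P(x)$. It
shows that almost every $P(x)$ is a linear subspace. The set $\{P(x)=U\}$ is
invariant under $\alpha$ and $V$. So we assume, for a contradiction, that almost
every $P(x)$ is a proper subspace.

We use an elementary covering fact. Let $B\in GL(U)$, $J=|\det B|$ and
$\beta=\|B^{-1}\|^{-1}\ge1$, and let $Y\subset U$ have diameter at most $1$. Then
$BY$ is covered by $C_0J$ sets of diameter at most $1$. If $Y$ lies within
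$\|B\|^{-1}$ of a proper affine subspace, then $C_0J/\beta$ such sets suffice. Here
$C_0$ depends only on $d$.

Fix a multiple $a$ of $\pm a_0$ for which $B=\rho(a)|_U$ has $\beta\ge(5C_0)^2$. Put
$g=\alpha(a)$, and take $\delta$ so small that $e^{3d\delta|a|}\le2$. By Lusin's
theorem there is a compact set $X$ with $\mu(X)\ge3/4$ on which $S$ and $P$ are
continuous and $P(x)$ is a proper subspace.

\medskip\noindent{\bf Claim 1.} {\it There is $\sigma>0$ such that if $x,x'\in X$,
$S(x)=S(x')$, $w\in U$, $|w|\le1$ and ${\rm dist}(x',\eta_wx)\le\sigma$, then
${\rm dist}(w,P(x))\le\|B\|^{-1}$.}

\medskip
Indeed, a limit of counterexamples would satisfy both $S(\eta_wx)=S(x)$ and
$w\notin P(x)$.

Call $j$ a \emph{good time} for $x$ if $g^jx\in X$. Let $X_n$ be the set of points
with at least $n/2$ good times in $[0,n)$. Then $\mu(X_n)\ge1/2$.

\medskip\noindent{\bf Claim 2.} {\it For all large $n$ there is a subset $\Omega$ of
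the ball of radius $1/2$ in $U$, of relative volume at least $1/3$, and there are
points $x_w,p_w\in\R^d$ for $w\in\Omega$, such that:

(i) the projections of the $x_w$ lie in $X_n$ and on a single $V$-orbit;

(ii) the $p_w$ lie in one fiber of $\Phi$ and in one ball of radius $O(n^{d+1})$;

(iii) $|g^jx_w-g^j\eta_wp_w|\to0$ as $n\to\infty$, uniformly in $w$ and in
$0\le j\le n$.}

\medskip\noindent{\it Proof of Claim 2.} Put $r=(2\|\rho(a)\|)^{-n}$ and
$R=e^{Kn}$, where $K$ is a large constant. By $V$-invariance of $\mu$ and Fubini's
theorem, there is $x$ such that $\mathcal V=\{v\in B_R:\eta_vx\in X_n\}$ fills at
least half of the ball $B_R\subset V$.

Apply Lemma \ref{equi} to the function
$\max(0,1-{\rm dist}(\cdot,\mathcal V)/r)$ on $\T^d$. For large $K$ it shows that
the $r$-neighborhood of $\mathcal V$ in $\T^d$ has volume at least $1/3$. By
Fubini's theorem again, there are $y\in[0,1]^d$ and a set $\Omega$ as in the claim
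such that $y+\Omega$ projects into this neighborhood.

For $w\in\Omega$ choose $v\in\mathcal V$ and $m\in\Z^d$ with $|v-m-y-w|\le r$, and
put $x_w=\eta_vx-m$. This gives (i), and
$$\Phi(x_w)=\Phi(x)+\pi^hy+w+e,\qquad |e|\le Cr.$$
Since $m^c$ is bounded, Proposition \ref{hol}(d) gives $|x_w-x|=O(n^{d+1})$. Define
$p_w$ by $x_w=\eta_{e^s}\eta_{e^u}\eta_wp_w$. Then (ii) holds, and (iii) follows from
parts (a) and (c) of Proposition \ref{hol}. This proves Claim 2.

\medskip
By Proposition \ref{hol}(b), the points $p_w$ are covered by
$O(n^{d(d+1)}e^{2d\delta|a|n})$ center balls of radius $e^{-2\delta|a|n}$. For large
$n$ this number is at most $2^n$. Sort the $w\in\Omega$ according to a ball
containing $p_w$ and according to the set of good times of $x_w$ in $[0,n)$. There
are at most $4^n$ classes.

Let $w,w'$ be in one class and let $j<n$. By \eqref{hyp}, the distance from
$g^j\eta_{w'}p_{w'}$ to
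$$g^j\eta_{w'}p_w=\eta_{B^j(w'-w)}\,g^j\eta_wp_w$$
is $O(e^{-\delta|a|n})$. Suppose that $|B^j(w'-w)|\le1$. By (iii) and uniform
continuity, for large $n$ the point $g^jx_{w'}$ is then within $\sigma$ of
$\eta_{B^j(w'-w)}g^jx_w$. Also $S(g^jx_w)=S(g^jx_{w'})$ by (i) and \eqref{Sinv}. If
$j$ is a good time, Claim 1 shows that $B^j(w'-w)$ is within $\|B\|^{-1}$ of the
proper subspace $P(g^jx_w)$.

Now subdivide the class successively, for $j=0,\dots,n$, into sets $Y$ with
${\rm diam}\,B^jY\le1$. By the covering fact, each step multiplies the number of
sets by at most $C_0J$, and by at most $C_0J/\beta$ at a good time. Each final set
has outer volume $O(J^{-n})$. Therefore
$${\rm vol}(\Omega)\le C\,4^nC_0^n\beta^{-n/2}\le C(4/5)^n.$$
For large $n$ this contradicts Claim 2. \qed

\section{Construction of the conjugacy}\label{s.conj}

\begin{prop}\label{conj}
There is a bi-H\"older homeomorphism $H$ of $\T^d$, homotopic to the identity, which
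conjugates $\alpha$ to an affine action. It satisfies $H\circ\eta_v=H+v$ and maps
center leaves onto cosets of $L^c$. Moreover
$\|D\alpha(a)|_{E^c}\|\le C(1+|a|)^d$.
\end{prop}

We look for $H$ in the form $\Phi+u$, with $u:\R^d\to L^c$. Put $q=\dim L^c$. If
$q=0$, take $u=0$ and go to Step 3 of \S\ref{ss.conj}. Otherwise we obtain $u$ by
averaging.

\subsection{An approximate center coordinate}

Choose bases $(e_i)$ of $L^s$ and $(e'_j)$ of $L^u$. For $v\in L^s$, $w\in L^u$ and
a real matrix $t=(t_{ij})$, define a homeomorphism of $\R^d$ by
$$\eta(v,w,t)=\eta_v\eta_w\prod_{i,j}[\eta_{t_{ij}e_i},\eta_{e'_j}],$$
with the factors in a fixed order and $[g,g']=gg'g^{-1}g'^{-1}$. By Proposition
\ref{nil}, on $\Lambda$ the commutator $[\eta_v,\eta_w]$ is central and additive in
each of $v,w$. It follows that $[\eta_{sv},\eta_w]=[\eta_v,\eta_{sw}]$ there, first
for rational $s$ and then for real $s$ by continuity. Hence on $\Lambda$
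\begin{align*}
\eta(v,w,t)\,\eta_{v'}&=\eta(v+v',w,t-v'\otimes w)&&(v'\in L^s),\\
\eta(v,w,t)\,\eta_{w'}&=\eta(v,w+w',t)&&(w'\in L^u).
\end{align*}
Let $Q_N=\{|v|\le N,\ |w|\le N,\ |t|\le N^2\}$, and define on all of $\R^d$
$$h_N(x)=\Ave_{(v,w,t)\in Q_N}\pi^c\big(\eta(v,w,t)x\big).$$

In this section $A\lesssim A'$ means $A\le CN^{C'\delta}A'$, where $C'$ depends only
on $(\rho,a_0,\lambda)$. Powers of $\log N$ are absorbed by this notation. The
function $h_N-\pi^c$ is periodic. By Proposition \ref{hol}(d), the first two
derivatives of $h_N$ along center leaves are $\lesssim1$.

The two changes of variables above preserve volume. If $|v'|,|w'|\le C\sqrt N$, they
move a fraction $O(N^{-1/2})$ of $Q_N$ out of $Q_N$. The integrand differs from
$\pi^cx$ by $O((\log N)^{d+1})$. So
\begin{equation}\label{almost}
|h_N(\eta_vx)-h_N(x)|\le CN^{-1/3}
\qquad(x\in\Lambda,\ v\in L^s\cup L^u,\ |v|\le C\sqrt N).
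\end{equation}

By Lemma \ref{equi} for $b=a_0$, there is $\kappa\in(0,1/3]$, depending only on
$\rho$ and $a_0$, with the following property. For large $N$, every point of the
unit ball of $L^c$ is within $N^{-\kappa}$ of $m^c$ for some $m\in\Z^d$ with
$|m|\le\sqrt N$. Put $\epsilon=N^{-\kappa/2}$. We take $\delta$ small enough that
each of the finitely many factors $N^{C'\delta}$ below is at most
$\epsilon^{-1/10}$.

For $y$ in the center plaque of $x$, let $\tau(y)$ be the orthogonal projection of
$y-x$ to $E^c_x$. We write $D^c$ for the derivative along center leaves.

\begin{lemm}\label{directions}
For all large $N$ and all $x\in\Lambda$:

(i) $D^ch_N(x):E^c_x\to L^c$ is invertible, and its inverse has norm $\lesssim1$.

(ii) For each unit linear form $\xi$ on $E^c_x$ there is $y\in\Lambda$, at center
distance $\lesssim\epsilon$ from $x$, such that $\xi(\tau(y))\gtrsim\epsilon$ and the
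values of $h_{2N}-h_N$ at $x$ and $y$ differ by $O(\epsilon^2)$.
\end{lemm}

\subsection{Proof of Proposition \ref{conj}}\label{ss.conj}

\emph{Step 1: $\Lambda$ is the whole space.} Suppose that $\Lambda$ meets a center
leaf without containing it. Then in some $C^2$ chart of this leaf there is a round
open ball, disjoint from $\Lambda$, with a point $x\in\Lambda$ on its boundary. Apply
Lemma \ref{directions}(ii) to the inward conormal at $x$. The resulting point
$y\in\Lambda$ has $\xi(\tau(y))\gtrsim\epsilon$ and $|\tau(y)|^2\lesssim\epsilon^2$.
For large $N$ it lies inside the ball, a contradiction. So $\Lambda$ is a union of
center leaves. By Proposition \ref{hol}(b) it is open, and hence it is the whole
space.

\emph{Step 2: convergence.} Let $\varphi$ be a coordinate of the periodic function
$h_{2N}-h_N$. Apply Lemma \ref{directions}(ii) with $\xi$ proportional to
$D^c\varphi(x)$. Taylor's formula gives
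$\epsilon\|D^c\varphi(x)\|\lesssim\epsilon^2$, so $\|D^c\varphi\|\lesssim\epsilon$
everywhere. Any two points of $\T^d$ are joined by a bounded number of short stable,
unstable and center curves. With \eqref{almost}, this shows that the oscillation of
$\varphi$ is $\lesssim\epsilon$.

Therefore $h_N-h_N(0)$ converges uniformly along $N=2^n$, together with its center
derivative. Call the limit $u$. Then $u-\pi^c$ is periodic, and $u\circ\eta_v=u$ by
\eqref{almost}. Moreover $\|D^cu-D^ch_N\|\lesssim\epsilon$. By Lemma
\ref{directions}(i) for one large $N=2^n$, the derivative $D^cu$ has a uniformly
bounded inverse. It is uniformly continuous along leaves, so $u$ is uniformly
bi-Lipschitz on small center plaques.

\emph{Step 3: the conjugacy.} Put $H=\Phi+u$. Then $H-{\rm Id}$ is periodic and
$H\circ\eta_v=H+v$. By parts (b) and (c) of Proposition \ref{hol}, $H$ is H\"older,
and $|x-y|\le C|H(x)-H(y)|^{\min(\theta,1)}$ for $y$ close to $x$. By invariance of
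domain, $H$ is a covering of $\T^d$. It is homotopic to the identity, so it is a
bi-H\"older homeomorphism. The fibers of $\Phi$ are the preimages of the cosets of
$L^c$. They are thus connected, and by Proposition \ref{hol}(b) they are the center
leaves.

The periodic function $H\alpha(a)H^{-1}-\rho(a)$ is invariant under translation by
$L^u$, which is dense in $\T^d$. So it is constant, and the conjugated action is
affine. Finally $D^cu\circ D\alpha(a)=\rho(a)\circ D^cu$ on $E^c$, which gives the
polynomial bound. \qed

\subsection{Proof of Lemma \ref{directions}}

For $m\in\Z^d$ put $T_m(z)=\eta_{-m^s}\eta_{-m^u}(z+m)$. This map preserves $\Lambda$
and each fiber of $\Phi$. Let $|m|\le\sqrt N$. Then $T_m^{\pm1}$ has center
derivative $\lesssim1$, and \eqref{almost} gives
\begin{equation}\label{return}
h(T_mz)=h(z)+m^c+O(\epsilon^2)\qquad(z\in\Lambda,\ h\in\{h_N,h_{2N}\}).
\end{equation}

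Consider the $m$ with $|m|\le\sqrt N$ and $|m^c|\le2$. The balls of radius
$\epsilon^2$ about the vectors $m^c$ cover the unit ball of $L^c$. The points $T_mx$
lie in the fiber of $x$, within distance $O((\log N)^{d+1})$ of $x$. So they are
covered by $\lesssim\epsilon^{-q}$ center balls of radius $\epsilon$.

Hence there is a set $\mathcal M$ of such $m$ for which all the $T_mx$ lie in one of
these center balls, while the $\epsilon^2$-neighborhood of
$\{m^c:m\in\mathcal M\}$ has volume $\gtrsim\epsilon^q$. By \eqref{return}, this
neighborhood has diameter $\lesssim\epsilon$. It therefore has width
$\gtrsim\epsilon$ in every direction. (This is where we use
$\dim E^c=\dim L^c$.) So for each unit linear form $\zeta$ on $L^c$ there are
$m,m'\in\mathcal M$ with $\zeta((m'-m)^c)\gtrsim\epsilon$.

The point $y=T_m^{-1}T_{m'}x\in\Lambda$ is at center distance $\lesssim\epsilon$
from $x$. By \eqref{return},
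$$h(y)-h(x)=(m'-m)^c+O(\epsilon^2)\qquad\text{for }h=h_N\text{ and }h=h_{2N}.$$
Put $A=D^ch_N(x)$. Taylor's formula gives $\zeta(A\tau(y))\gtrsim\epsilon$. Thus
$|\zeta\circ A|\gtrsim1$ for every $\zeta$, which is (i). For (ii), take $\zeta$
positively proportional to $\xi\circ A^{-1}$ and use $\|A\|\lesssim1$. \qed

\section{Crossing the walls}\label{s.wall}

By Proposition \ref{conj}, the center bound in \eqref{hyp} now holds for every
$\delta>0$. We put $\eta_v=H^{-1}\circ(H+v)$ for all $v\in\R^d$. For a subspace
$V\subset\R^d$, let $W^V$ be the foliation by the orbits of $\{\eta_v:v\in V\}$.

Call a chamber $\cC$ \emph{hyperbolic} if there are a continuous $\alpha$-invariant
splitting $E^-\oplus E^c\oplus E^+$ and an element $a_1\in\cC\cap\Z^k$ such that
$\alpha(a_1)$ contracts $E^-$ and expands $E^+$ exponentially. The chamber of $a_0$
is hyperbolic.

In a hyperbolic chamber, each unstable leaf of $\alpha(a_1)$ lies in a leaf of
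$W^+:=W^{L^+(a_1)}$, and each stable leaf lies in a leaf of $W^-:=W^{L^+(-a_1)}$. The
total dimensions agree. By invariance of domain and connectedness, $W^\pm$ are
therefore the strong foliations of $\alpha(a_1)$. In particular they have uniformly
$C^\infty$ leaves, tangent to the H\"older bundles $E^\pm$.

\begin{prop}\label{wall}
Every chamber is hyperbolic. Moreover, let $b$ be an admissible point of the
boundary of a chamber $\cC$. Let $\ker\chi$ be the wall through $b$, with $\chi>0$
on $\cC$, and let $b_n\in\Z^k$ be such that $b_n-nb$ is bounded. Then there is a
continuous invariant splitting $E^+=E^\chi\oplus E^b$, with
$\dim E^\chi=\dim U_\chi$, such that
\begin{equation}\label{split}
\|D\alpha(\pm b_n)|_{E^\chi}\|\le e^{o(n)},\qquad
\|D\alpha(-b_n)|_{E^b}\|\le Ce^{-cn}.
\end{equation}
\end{prop}

\begin{proof}
Assume first that $\cC$ is hyperbolic. Put $V=L^+(b)$ and $p=\dim U_\chi\ge0$, so
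that $W^+=W^{U_\chi\oplus V}$. We may assume that $b_0=0$ and $\chi(b_n)\le0$. Put
$g_n=\alpha(-b_n)$, and let $\sigma_1\ge\sigma_2\ge\cdots$ be the singular values of
$Dg_n|_{E^+_x}$. All estimates below are uniform in $x$.

\medskip\noindent{\bf Claim 1.} {\it Every $a\in\cC\cap\Z^k$ expands $E^+$
exponentially. The first two derivatives of $g_n$ along $W^+$ are at most
$e^{o(n)}$.}

\medskip
Let $\gamma=\lim\frac1n\log\sup\|D\alpha(-na)|_{E^+}\|$, and suppose that
$\gamma\ge0$. By \S\ref{a.growth}(ii), the second derivatives of $\alpha(-na)$ along
$W^+$ are at most $e^{2\gamma n+o(n)}$. Since $H$ is bi-H\"older, $\alpha(-na)$ maps
unit balls of $W^+$ to sets of diameter $O(e^{-cn})$. By interpolation, the first
derivatives are at most $e^{(\gamma-c/2)n+o(n)}$, which contradicts the definition
of $\gamma$. So $\gamma<0$.

For each $\eps>0$ there is $a\in\cC\cap\Z^k$ such that every $b_n$ is within
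$\eps n+O(1)$ of a nonnegative integer multiple of $a$. This gives the bound on
$Dg_n$, and \S\ref{a.growth}(ii) gives the bound on the second derivatives.

\medskip\noindent{\bf Claim 2.} $\sigma_{p+1}\le Ce^{-cn}$.

\medskip
Take a $(p+1)$-dimensional subspace of $E^+_x$ on which $Dg_n$ multiplies lengths by
at least $\sigma_{p+1}$. View its sphere of radius $s$ in the leaf through a chart.
By the Borsuk--Ulam theorem, the $U_\chi$-component of $H$ takes the same value at
two antipodal points $y,y'$. Then $y'=\eta_vy$ with $v\in V$ bounded, so
$|g_ny-g_ny'|\le Ce^{-c_1n}$ for some $c_1>0$. Taylor's formula and Claim 1 give
$$2s\,\sigma_{p+1}\le Ce^{-c_1n}+s^2e^{o(n)}.$$
Now take $s=e^{-c_1n/2}$.

\medskip\noindent{\bf Claim 3.} {\it If $p\ge1$, then $\sigma_p\ge e^{-o(n)}$.}

\medskip
Otherwise, by Claim 1, there are $\eps>0$, arbitrarily large $n$, and points $x$
with $\|\wedge^pDg_n|_{E^+_x}\|\le e^{-\eps n}$. We construct an orbit of $g_{2n}$
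which repeats this behavior forever.

Write $\R^d=V^-\oplus V'$, where $V^-=L^+(-b)$ and $V'$ is the sum of the remaining
weight spaces. The maps $\rho(-b_j)$ expand $V^-$ exponentially, and they grow at
most polynomially on $V'$. For a small $\eps'>0$ put
$$D=\{v\in V^-:|\rho(-b_n)v|\le e^{-2\eps'n}\},\qquad
D'=\{v'\in V':|v'|\le e^{-2\eps'n}\}.$$
Let $Y\subset\T^d$ be the union of the slices $H^{-1}(H(x)+v'+D)$ over $v'\in D'$.

The set $\rho(-b_{2n})D$ contains a ball of $V^-$ of radius $e^{c_2n}$, with $c_2>0$
independent of $\eps'$. If $\eps'$ is small, Lemma \ref{equi} shows that the ball of
half this radius is $e^{-3\eps'n}$-dense in $\T^d$. So the image of each slice under
$g_{2n}$ contains a slice. Taking an intersection of nested compact sets, we find a
forward orbit of $g_{2n}$ inside $Y$. Hence $g_{2n}$ has an ergodic invariant measure
$\nu$ supported in $Y$.

For $y\in Y$ and $j\le n$, the distance between $g_jy$ and $g_jx$ is exponentially
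small in $n$. Write $Dg_n$ at $x$ and at $y$ as products of $n$ bounded factors, and
expand the difference as a telescoping sum. The bundle $E^+$ is H\"older, and all
partial products are at most $e^{o(n)}$ by Claim 1. So for some $c_3>0$
$$\|\wedge^pDg_n|_{E^+_y}\|\le e^{-\eps n}+e^{-c_3n}.$$
By Claim 1 again, $\|\wedge^pDg_{2n}|_{E^+}\|<1$ on $Y$ if $n$ is large.

Thus at most $p-1$ Lyapunov exponents of $(g_{2n},\nu)$ along $E^+$ are nonnegative.
By the stable manifold theorem (\S\ref{a.three}), some leaf of $W^+$ contains a disc
of dimension at least $\dim V+1$ whose points are mutually asymptotic under
$g_{2n}$. The eigenvalues of $\rho(-b_{2n})$ on $U_\chi$ have modulus at least $1$.
So $H$ embeds this disc in a coset of $V$, which is impossible. This proves Claim 3.

\medskip
If $p=0$, Claim 2 is \eqref{split}. Otherwise put $a=b_t$, with $t$ large. Since
$na-b_{nt}=O(n)$, the singular values of $D\alpha(-na)$ and of $Dg_{nt}$ on any
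invariant subbundle agree up to a factor $e^{Cn}$, with $C$ independent of $t$. By
Claims 2 and 3, the ratio $\sigma_{p+1}/\sigma_p$ for $D\alpha(-na)|_{E^+}$ decays
exponentially. The Bochi--Gourmelon theorem (\S\ref{a.three}) gives a dominated
splitting $E^+=E^\chi\oplus E^b$ for $\alpha(-a)$, in which $E^\chi$ carries the $p$
largest singular values. It is unique, hence $\alpha$-invariant.

By the same comparison, the singular values of $Dg_{nt}|_{E^\chi}$ are at least
$e^{-2Cn-o(n)}$. For large $t$ this exceeds the bound of Claim 2. So up to constants
they are $\sigma_1,\dots,\sigma_p$, and the remaining singular values are those on
$E^b$. Claims 1--3 now give \eqref{split}.

The same argument for $(-\cC,-b,-\chi)$ gives $E^-=E^{-\chi}\oplus E^{-b}$. Put
$a'=b_t-ja_1$, with $j$ large and $t$ much larger than $j$. Then $a'$ lies in the
chamber $\cC'$ adjacent to $\cC$ at $b$. By \eqref{split}, $\alpha(a')$ expands
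$E^b\oplus E^{-\chi}$ and contracts $E^{-b}\oplus E^\chi$. So $\cC'$ is hyperbolic.
Every chamber is reached from the chamber of $a_0$ by finitely many such crossings.
\end{proof}

\section{Proof of Theorem \ref{main2}}\label{s.smooth}

It remains to show that $H$ is a $C^\infty$ diffeomorphism. We consider pairs of
subspaces $(U,V)$ of two kinds: the pair $(L^c,L^u)$, and the pairs
$(U_\chi,L^+(b))$, where $\chi$ is a nonzero weight and $b\in\ker\chi$ is
admissible.

\begin{lemm}\label{distortion}
The leaves of $W^U$ are uniformly $C^\infty$, and they are tangent to $E^c$ or
$E^\chi$ respectively. For $v\in V$ with $|v|\le N$, the derivatives of $\eta_v$
along $W^U$ of any fixed positive order are at most $N^{o(1)}$.
\end{lemm}

\begin{proof}
For $U=L^c$ this follows from \S\ref{a.fol} and the proof of Proposition
\ref{hol}(d), since $\delta$ can now be taken arbitrarily small.

For $U=U_\chi$, let $\cC$ and $\cC'$ be the chambers adjacent at $b$, with $\chi>0$
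on $\cC$. The local leaf $W^U(x)$ is the intersection of the local leaves
$W^+_\cC(x)$ and $W^-_{\cC'}(x)$. The second of these is a smooth graph over
$E^-_{\cC'}(x)$ with values in $E^b_x\oplus E^{-\chi}_x\oplus E^c_x$. Keep only the
$E^b_x$-component of the equation of this graph. Inside $W^+_\cC(x)$ it defines a
smooth disc tangent to $E^\chi_x$, with uniform size and bounds. Near $x$ this disc
contains the topological manifold $W^U(x)$, which has the same dimension. So the two
coincide locally.

For $a\in\cC\cap\Z^k$ with direction close to $b$, the bundle $E^b$ is the fast part
of the unstable bundle $E^+$ of $\alpha(a)$. By \S\ref{a.fol}, it is tangent to a
foliation which is uniformly $C^\infty$ inside the leaves of $W^+_\cC$. Curves
tangent to $E^b$ are contracted exponentially by $\alpha(-b_n)$, so they lie in
leaves of $W^V$. By equality of dimensions, this foliation is $W^V$. The map $\eta_v$
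is its holonomy between leaves of $W^U$, and so it is uniformly $C^\infty$ along
$W^U$ for $|v|\le1$.

For $|v|\le N$ write $\eta_v=\alpha(b_n)\eta_{v'}\alpha(-b_n)$ with $|v'|\le1$ and
$n=O(\log N)$. Then apply \eqref{split} and \S\ref{a.growth}(ii).
\end{proof}

Let $\pi_U$ be the projection to $U$ along the other weight spaces, and put
$H_U=\pi_UH$. The function $\varphi=\pi_U({\rm Id}-H^{-1})$ is periodic and H\"older.
For $v\in V$,
$$H_U(x)=H_U(\eta_vx)=\pi_U(\eta_vx)+\varphi(H(x)+v).$$
Average this identity over the ball $B_N\subset V$. Lemma \ref{equi} gives, for some
$\kappa>0$,
$$H_U=k_N+\int_{\T^d}\varphi+O(N^{-\kappa}),\qquad
k_N(x)=\Ave_{v\in B_N}\pi_U(\eta_vx).$$
So $k_{2N}-k_N=O(N^{-\kappa})$, while its derivatives of each order along $W^U$ are
at most $N^{o(1)}$ by Lemma \ref{distortion}. By interpolation, the series
$\sum_n(k_{2^{n+1}}-k_{2^n})$ converges uniformly together with all its derivatives
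along $W^U$. The other components of $H$ are constant on the leaves. Hence $H$ is
uniformly $C^\infty$ along $W^U$, and its leafwise derivative is continuous on
$\T^d$.

The set where this derivative is singular is closed. It is invariant under the
$\eta_v$ with $v\in V$, whose orbits are dense. It is not all of $\T^d$, by Sard's
theorem, because $H$ maps leaves onto cosets of $U$. So it is empty. Therefore
$H^{-1}$ has bounded derivatives of all orders along $U$.

The spaces $U$ span $\R^d$. So the Fourier coefficients of $H^{-1}-{\rm Id}$ decay
faster than any power, and $H^{-1}$ is $C^\infty$. Its derivative maps $L^c$ onto
$E^c$ and each $U_\chi$ onto $E^\chi$. These bundles are linearly independent.
Indeed, each of them lies in one summand of the splitting of each chamber, and any
two of them lie in different summands for some chamber. Thus $DH^{-1}$ is invertible
everywhere, and $H$ is a $C^\infty$ diffeomorphism. \qed

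\section{Proof of Theorem \ref{main}}\label{s.main}

For an affine action, every element lying on no wall is partially hyperbolic with
center $L^c$, and its strong leaves are affine subspaces. The properties in (3) are
preserved by smooth conjugacy. So (1) implies (3).

If the center exponents vanish, then \S\ref{a.growth}(i), applied to the generators
and their inverses, gives the center bound in \eqref{hyp} for every $\delta>0$. So
(2) implies (1) by Theorem \ref{main2}.

Assume (3). Call $a$ \emph{regular} if $\alpha(a)$ is partially hyperbolic with
center $E^c$. Call the Lyapunov functionals of the bundle $T\T^d/E^c$
\emph{transverse}; they are nonzero. Let $\omega$ be a center exponent and $\chi$ a
transverse exponent of the same ergodic measure. For regular $a$, domination gives
$\omega(a)<\chi(a)$ if $\chi(a)>0$, and $\omega(a)>\chi(a)$ if $\chi(a)<0$.
Approaching $\ker\chi$ from both sides, we see that $\omega$ vanishes on it. So
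$\omega$ is a multiple of $\chi$.

Suppose that some ergodic measure $\nu$ has a center exponent $\omega\ne0$. Then all
its transverse exponents are multiples of $\omega$. For regular $a$, let $\Pi_a$ be
the projection of $T\T^d/E^c$ onto the unstable bundle of $\alpha(a)$ along the
stable bundle. These projections are continuous, and they commute because all the
bundles are $\alpha$-invariant. So $\Pi_a(1-\Pi_{a'})$ is a continuous field of
projections, and it has constant rank. If $\omega(a),\omega(a')>0$, it vanishes
$\nu$-almost everywhere, and hence everywhere.

Thus $\Pi_a$ is the same for all regular $a$ with $\omega(a)>0$. Every transverse
exponent of every ergodic measure has constant sign on these elements, so it is a
multiple of $\omega$. The same is then true of every center exponent. By
\S\ref{a.growth}(i), the exponential growth rate of $\|D\alpha(na)\|$ is at most
$C|\omega(a)|$. This rate is at least the logarithm of the spectral radius of
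$\rho(a)$. So all weights of $\rho$ are multiples of $\omega$, which contradicts
Lemma \ref{equi}. Hence (3) implies (2). \qed

\section{Appendix}

\subsection{Equidistribution}\label{a.equi}

We prove Lemma \ref{equi}. On an irreducible rational quotient of $\R^d$, the
representation $\rho$ acts by units of a number field. If the weights of the quotient
were all proportional, the logarithmic embedding would map these units, with finite
kernel, to a discrete subgroup of a line. This is excluded by (HR). So each such
quotient has two independent weights. Its weights sum to zero, counted with
multiplicity, so one of them is positive at any admissible $b$.

The smallest rational subspace containing $V=L^+(b)$ is $\rho$-invariant. By the
above it is $\R^d$. The space $V$ has a basis with algebraic entries. So Liouville's
inequality gives an $l$ such that, for each $m\in\Z^d\setminus\{0\}$, the restriction
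of $\langle m,\cdot\rangle$ to $V$ has norm at least $c|m|^{-l}$. The average of
$e^{2\pi i\langle m,v\rangle}$ over $B_N$ is therefore $O(|m|^l/N)$. The lemma
follows by approximating $\varphi$ with its Fej\'er mean of degree a small power of
$N$.

\subsection{Growth of derivatives}\label{a.growth}

(i) Let $E$ be a continuous $\alpha$-invariant subbundle. Then
$\lim\frac1n\log\sup\|D\alpha(na)|_E\|$ is the maximum, over the ergodic
$\alpha$-invariant measures, of the top exponent of $\alpha(a)$ on $E$.

With $\alpha(a)$-invariant measures this is proved in \cite{Sc}. The maximizing
measures form a compact convex set preserved by $\alpha$, because the integrated top
exponent is affine and upper semicontinuous. This set contains an $\alpha$-invariant
measure by the Markov--Kakutani theorem, and we pass to an ergodic component.

(ii) Consider a sequence of maps taken from a finite set of elements of $\alpha$, and
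an invariant foliation with uniformly $C^r$ leaves. Suppose that, for every $n$, each
composition of $n$ consecutive maps has leafwise derivative $O(e^{\gamma n})$, where
$\gamma>0$. Then its leafwise derivatives of order $r$ are $O(e^{r\gamma n})$.

Indeed, by the chain rule and induction on $r$, they are bounded by a constant times
$\sum_{j\le n}e^{\gamma(n-j)}e^{r\gamma j}$.

\subsection{Invariant foliations}\label{a.fol}

Let $f$ be a $C^\infty$ partially hyperbolic diffeomorphism. The bundles $E^s$ and
$E^u$ are H\"older, and their leaves are uniformly $C^\infty$. If $E^u$ has a
dominated splitting, its fast part is tangent to a foliation which is uniformly
$C^\infty$ inside each unstable leaf. This follows from the $C^r$ section theorem
\cite{HPS}.

Assume now \eqref{hyp} with $\delta|a_0|<\lambda$. If $W^s$ and $W^u$ are
quasi-isometric, then $E^c$, $E^s\oplus E^c$ and $E^c\oplus E^u$ are locally uniquely
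integrable \cite{B}. For any given $r$, if $\delta|a_0|/\lambda$ is small enough in
terms of $r$, then $f$ is $r$-normally hyperbolic and $r$-bunched. The leaves of
these three foliations are then uniformly $C^r$. So are the local stable and unstable
holonomies between center leaves inside a center-stable or center-unstable leaf. See
\cite{HPS,PSW,Wi}.

\subsection{Three quoted theorems}\label{a.three}

\emph{Gleason--Palais} \cite[\S7]{GP}. Let $\cL$ be a topological group which admits
a continuous injection into $\R^d$. With the topology generated by the path
components of its open sets, $\cL$ is a Lie group. The two topologies have the same
continuous paths.

\emph{Bochi--Gourmelon} \cite{BG}. Let $A$ be a continuous automorphism of a vector
bundle over a homeomorphism of a compact space. If
$\sigma_{p+1}(A^n)/\sigma_p(A^n)\le Ce^{-cn}$ uniformly, then $A$ has a continuous
dominated splitting whose dominating bundle has dimension $p$.

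\emph{Stable manifolds} \cite{Ru}. Let a diffeomorphism preserve an ergodic measure
and a foliation with uniformly $C^2$ leaves, and suppose that it has $l$ negative
Lyapunov exponents along the foliation. Then almost every point lies in an
$l$-dimensional embedded disc of its leaf whose diameter tends to zero exponentially
under forward iteration.

\end{document}
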